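\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\cT{\mathcal{T}}
\def\CO{\mathcal{CO}}
\def\OC{\mathcal{OC}}
\def\CY{\mathcal{CY}}
\def\bk{\mathbf{k}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\sK{\mathsf{K}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\ev{\mathrm{ev}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\tr}{tr}

\title{Reconstructing the big relative Fukaya category from quantum cohomology}
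\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sheridan has constructed the big relative Fukaya category, together with its closed--open and open--closed maps. We prove that genus-zero Gromov--Witten theory determines this category wherever the big quantum cohomology ring is regular. At such a point, the corresponding summand of the Fukaya category is either zero, or equivalent to the category of matrix factorizations of an isolated singularity which can be read off from the quantum product. Its bulk deformations are given by unfolding the singularity. Consequently, for Landau--Ginzburg mirrors with isolated critical points, closed-string mirror symmetry implies homological mirror symmetry for every non-zero summand. The proof rests on a Legendre transform for curved deformations of $A_\infty$ algebras, and involves no computation of holomorphic discs.
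\end{abstract}

\section{Introduction}

\subsection{Overview of results and relation to previous work}

The big relative Fukaya category of \cite{She25} is a foundation for the programme of \cite{GPS,GS}, which recovers rational Gromov--Witten invariants from the Fukaya category and so deduces enumerative mirror symmetry from homological mirror symmetry. This paper goes in the opposite direction. We show that if quantum cohomology looks like that of a Landau--Ginzburg model with isolated critical points, then so does every non-zero summand of the Fukaya category. The only information needed about Lagrangians is that one of them has non-zero Floer cohomology in the summand. Its topology and its $A_\infty$ structure play no role.

The closest earlier results are of two kinds. There are criteria for a given collection of Lagrangians to split-generate \cite{Abo,She16,Gan,PS,San,EL}, now available for all compact symplectic manifolds \cite{AFOOO}. In particular, it is known that a non-zero object generates when its summand of quantum cohomology is a field. There are also identifications of Fukaya categories with matrix factorizations, which start from a computation for a special Lagrangian: a torus in \cite{CHL,Smi,EL}, an immersed sphere in \cite{She16}. To our knowledge, no previous theorem identifies a non-semisimple Fukaya category from closed-string data alone.

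\begin{rem}
The closed-string counterpart of our result is Hertling's theorem that an $F$-manifold with smooth analytic spectrum is the base of the unfolding of a singularity \cite[Chapter 5]{Her}. Our proof is guided by the picture of Kapustin--Rozansky \cite{KR} and Teleman \cite{Tel}, in which a family of categories over a base is supported on a Lagrangian in its cotangent bundle, and can be Legendre transformed. The principle that a deformation of a category is the same as a linear structure over a polynomial ring appears in \cite{Pre,BKP}. We use none of these works as input, but give a direct construction in Section \ref{sec:legendre}.
\end{rem}

\subsection{Geometric data}

We fix geometric data as in \cite[Section 1.2]{She25}, satisfying the ampleness and semipositivity conditions imposed there. For example, they may come from a smooth complex projective variety $X$ with a suitable normal crossings divisor $D$. Let $2n$ be the real dimension of $X$.

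Let $\Lambda$ be the Novikov field over $\C$ with real exponents, which is algebraically closed. Let $\Lambda_0$ be its valuation ring, filtered by the powers of $T^a$ for some small $a>0$. We reduce all gradings to $\Z/2$, and fix a morphism of coefficient rings $R^{\mathrm{big}} \to \Lambda_0$. The basic example weights discs by their area, and sends the bulk variables to the coordinates of a Morse cocycle representing a class in $H^{\ev}(X;T^a\Lambda_0)$. This class may have a component along the unit, which plays the role of the value of the disc potential. We set
$$\cF := \cF^{\mathrm{big}}(X,D;\Lambda_0)^{\mathrm{bc}} \otimes_{\Lambda_0} \Lambda,$$
and write $QH$ for the corresponding quantum cohomology algebra over $\Lambda$.

Let $e \in QH^{\ev}$ be a primitive idempotent. The closed--open map makes $e$ act on the split-closed category $\Perf(\cF)$, and we denote the corresponding summand by $\cF_e$. Thus each object $L$ has a summand $L_e \in \cF_e$.

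\subsection{Big quantum cohomology}

Let $\alpha_1,\ldots,\alpha_r$ be a basis of $H^{\ev}(X;\Lambda)$. Adding $\sum y_a\alpha_a$ to the bulk class deforms $QH^{\ev}$ to a commutative algebra $\cQ$, which is free of rank $r$ over $\Lambda[[y]]$. The idempotent $e$ lifts uniquely to $\cQ$. It determines a local factor $\cQ_e$, which deforms $Q_e := e \star QH^{\ev}$.

\begin{defn}
Big quantum cohomology is \emph{regular at $e$} if $\cQ_e$ is a regular local ring.
\end{defn}

This holds if $Q_e$ is a field, but it does not require $Q_e$ to be reduced. For example, it holds for coadjoint varieties, whose non-reduced factors are Jacobian rings of simple singularities \cite{CKMPS,PeSm}.

Suppose that it holds. Let $\fn \subset Q_e$ be the maximal ideal and $m = \dim \fn/\fn^2$. Choose the basis so that $\alpha_1,\ldots,\alpha_m$ lie in $\fn$ and generate it. Write $\eta_a \in \cQ_e$ for the image of $\alpha_a$, and put $p_i = \eta_i$ for $i \le m$ and $y' = (y_{m+1},\ldots,y_r)$. In Lemma \ref{lem:gen} we show that $\cQ_e = \Lambda[[p,y']]$, and that there is a unique $U \in \Lambda[[p,y']]$ with $U(0)=0$ and
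\begin{equation}\label{eq:U}
dU = \sum_{i \le m} y_i\, dp_i - \sum_{a>m} \eta_a\, dy_a .
\end{equation}

\begin{defn}
The \emph{generating family} and the \emph{potential} at $e$ are
$$F(p,y) := U(p,y') - \sum_{i \le m} y_ip_i, \qquad w(p) := F(p,0).$$
We put $w^\natural = w$ if $m \equiv n \bmod 2$. Otherwise we put $w^\natural = w + x^2$, where $x$ is an additional variable.
\end{defn}

These series are determined by the genus-zero Gromov--Witten invariants of $X$, and $Q_e$ is the Jacobian ring $\Jac(w)$.

\subsection{Matrix factorizations}

We write $\MF(w)$ for the $\Z/2$-graded dg category of finite-rank matrix factorizations of $w$ over the power series ring. Here are our main results.

\begin{thm}\label{thm:main}
Suppose that big quantum cohomology is regular at $e$, and that $\cF_e \neq 0$. Then there is a $\Lambda$-linear quasi-equivalence
$$\cF_e \simeq \MF(w^\natural).$$
It identifies the closed--open map on $Q_e$ with the natural isomorphism $\Jac(w) \to HH^*(\MF(w^\natural))$.
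\end{thm}

The equivalence extends over the formal neighbourhood of the bulk class.

\begin{thm}\label{thm:big}
In the situation of Theorem \ref{thm:main}, let $L$ be a finite direct sum of objects with $L_e \neq 0$. Then $L_e$ is a split-generator. Its endomorphism algebra in the big relative Fukaya category, a curved $A_\infty$ algebra over $\Lambda[[y]]$, is equivalent to $\End(E)[[y]]$ with curvature $w-F$, where $E$ is a split-generator of $\MF(w^\natural)$.
\end{thm}

The regularity hypothesis follows from a very weak form of closed-string mirror symmetry, which involves neither pairings nor flat connections.

\begin{thm}\label{thm:mirror}
Let $G \in \Lambda[[x_1,\ldots,x_d,y]]$ vanish at the origin, with $d \equiv n \bmod 2$. Suppose there is an isomorphism of $\Lambda[[y]]$-algebras
$$\cQ_e \cong \Lambda[[x,y]]/(\partial G/\partial x_1,\ldots,\partial G/\partial x_d)$$
which sends each $\eta_a$ to $-\partial G/\partial y_a$. Then either $\cF_e = 0$ or $\cF_e \simeq \MF(G|_{y=0})$.
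\end{thm}

The following example shows how little input from Floer theory is needed.

\begin{cor}\label{cor:IG}
Let $X = IG(2,2k)$ be the symplectic Grassmannian, $k \ge 3$, and $D$ a general hyperplane section. Take the bulk class to be zero, and let $e$ correspond to the unique non-reduced factor of $QH$. Then $\cF_e \simeq \MF(x^k)$. Any two Lagrangian spheres in the Liouville subdomain define isomorphic objects up to shift, and have Floer cohomology of rank two.
\end{cor}

\begin{rem}
Our theorems do not produce Lagrangians, so the alternative $\cF_e = 0$ has to be excluded geometrically. They say nothing about Calabi--Yau manifolds, for which $\cQ$ is never reduced. The only facts about $\cF$ used in their proofs are listed in Proposition \ref{prop:input}, so they apply to any version of the Fukaya category for which that proposition holds.
\end{rem}

The proof has two parts. In Section \ref{sec:legendre} we exchange the deformation parameters $y_1,\ldots,y_m$ with their Kodaira--Spencer classes $p_1,\ldots,p_m$. Regularity says that the resulting deformation over $\Lambda[[p,y]]$ has scalar Kodaira--Spencer classes, so it is trivial up to scalar curvature. This shows that the category generated by $L_e$ is the tensor product of $\MF(w)$ with an unknown algebra $B$. In Section \ref{sec:main} we use the Cardy condition to show that $B$ is Morita equivalent to a Clifford algebra.

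\section{Algebraic preliminaries}

In Sections 2 and 3, $\bk$ is a field of characteristic zero. Everything is $\Z/2$-graded, and signs follow the Koszul rule. An \emph{algebra} is an uncurved, cohomologically unital $A_\infty$ algebra over $\bk$. It is \emph{proper} if its cohomology is finite-dimensional. We normalize signs so that twisting a curved dg algebra with curvature $h$ by an odd element $\delta$ gives curvature $h + d\delta + \delta^2$. The opposite convention would reverse the signs of all potentials.

We repeatedly use the following fact: a complex with a complete, bounded-below filtration is acyclic if its associated graded is.

\subsection{Deformations}

Let $R = \bk[[z_1,\ldots,z_s]]$, with maximal ideal $\fm$. A \emph{deformation} $\cA$ of an algebra $A$ over $R$ is an $R$-linear curved $A_\infty$ structure $\mu$ on $A[[z]]$ which reduces to $A$ modulo $\fm$. Its Hochschild cochain complex is $CC^*(A)[[z]]$ with differential $[\mu,-]$. The cohomology is denoted $HH^*(\cA/R)$, and contains the \emph{Kodaira--Spencer classes}
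$$\KS(\partial/\partial z_j) := [\partial \mu/\partial z_j].$$

An \emph{equivalence} is a curved $A_\infty$ morphism $\Phi$, with $\Phi^0 \equiv 0 \bmod \fm$, which is a quasi-isomorphism modulo $\fm$. Deformations are \emph{equivalent} if they are joined by a chain of these. An equivalence induces an isomorphism of $R$-algebras on $HH^*$ which matches Kodaira--Spencer classes. Indeed, both Hochschild complexes map multiplicatively to $hom(\Phi,\Phi)$, as in \cite[Section 2.7]{She25}, and these maps are quasi-isomorphisms modulo $\fm$. Differentiating the equation for $\Phi$ shows that the images of the two Kodaira--Spencer cocycles differ by the coboundary of $\partial\Phi/\partial z_j$.

For strictly unital deformations we always use normalized cochains. For $g \in \fm$, we then let $\cA(g)$ be the result of adding $g \cdot 1$ to the curvature. This changes neither the Hochschild differential nor the cup product, and it adds $\partial g/\partial z_j$ to $\KS(\partial/\partial z_j)$. A strictly unital morphism $\cA \to \cA'$ is also a morphism $\cA(g) \to \cA'(g)$.

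\begin{lem}\label{lem:normal}
Let $\cA$ be a deformation of a proper algebra $A$, and $\epsilon \in H(A)$ an even central idempotent. Then $\cA$ is equivalent to a product $\cA_1 \times \cA_2$ of strictly unital deformations of minimal algebras $A_1$ and $A_2$, whose cohomologies are $\epsilon H(A)$ and $(1-\epsilon)H(A)$.

Moreover, an idempotent in $HH^*(\cA_1/R)$ whose length-zero component reduces to the unit modulo $\fm$ is equal to $1$.
\end{lem}
\begin{proof}
The idempotent $\epsilon$ splits the free module into two summands with no morphisms between them. So $A$ is quasi-isomorphic to a product $A_1 \times A_2$ of strictly unital minimal algebras. By homological perturbation, $\cA$ is equivalent to a deformation of this product.

The product of the normalized Hochschild complexes of $A_1$ and $A_2$ is a quasi-isomorphic dg Lie subalgebra of $CC^*(A_1 \times A_2)$. Hence each Maurer--Cartan element is gauge equivalent to one in this subalgebra. This is \cite[Theorem 2.4]{GM}, whose order-by-order proof applies equally to $\Z/2$-gradings.

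For the last claim, cup product with the given class is a quasi-isomorphism. One sees this by reducing modulo $\fm$ and then filtering by length. An invertible idempotent equals $1$.
\end{proof}

\begin{lem}\label{lem:trivial}
Let $\cE$ be a strictly unital deformation of $B$ over $R$. Suppose that, for every $N$, all its Kodaira--Spencer classes vanish in the Hochschild cohomology of $\cE/\fm^N$ over $R/\fm^N$. Then there is a strictly unital equivalence from $\cE$ to the trivial deformation $B[[z]]$.
\end{lem}
\begin{proof}
Suppose that $\mu \equiv \mu_B + \nu \bmod \fm^{N+1}$, where $\nu$ is homogeneous of degree $N \ge 1$ in $z$. Modulo $\fm^N$, the Hochschild differential is $[\mu_B,-]$ and the Kodaira--Spencer cocycles are the $\partial\nu/\partial z_j$. These are therefore $[\mu_B,-]$-exact. Euler's identity gives $\nu = [\mu_B,\xi]$, for a normalized cochain $\xi$ which is homogeneous of degree $N$.

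Exponentiating $\xi$ gives a strictly unital isomorphism to a deformation which is trivial modulo $\fm^{N+1}$. This deformation again satisfies the hypothesis. The infinite composition of these isomorphisms converges.
\end{proof}

\subsection{Koszul complexes}

Let $\Theta$ be the exterior algebra on odd generators $\theta_1,\ldots,\theta_m$, with augmentation $\pi:\Theta \to \bk$. The matrix algebra $C = \End(\Theta)$ is generated by the $\theta_i$ and by $\iota_i = \partial/\partial\theta_i$. Given even variables $t_1,\ldots,t_m$, we grade $C[t]$ by \emph{weight}, giving $t_i$ and $\theta_i$ weight $1$, and $\iota_i$ weight $-1$. The element $\delta_0 = \sum t_i\iota_i$ has weight $0$ and square $0$.

\begin{lem}\label{lem:koszul}
The map $x \mapsto \pi \circ x|_{t=0}$ is a surjective quasi-isomorphism
$$(C[t],[\delta_0,-]) \to (\Hom(\Theta,\bk),0).$$
In particular, $C[t]$ is acyclic in positive weights.
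\end{lem}
\begin{proof}
The differential sends $\theta_i \mapsto t_i$ and $\iota_i \mapsto 0$. So $C[t]$ is the tensor product of the Koszul resolution of $\bk$ with the exterior algebra on the $\iota_i$. The latter maps isomorphically to $\Hom(\Theta,\bk)$, and lies in weights $\le 0$.
\end{proof}

\subsection{Matrix factorizations with coefficients}

Let $w \in (p)^2 \subset \bk[[p_1,\ldots,p_m]]$ have finite-dimensional Jacobian ring, and write $w = \sum p_iw_i$. The Koszul factorization is $K = (\Theta[[p]], \sum p_i\iota_i + w_i\theta_i)$. We denote its endomorphism dg algebra by $\sK_w$. We use the following results of Dyckerhoff \cite[Sections 4--7]{Dyc}:
\begin{itemize}
\item $\MF(w) \simeq \Perf(\sK_w)$, and $\sK_w$ is smooth and proper;
\item the action of $\bk[[p]]$ induces an isomorphism $\Jac(w) \cong HH^*(\sK_w)$;
\item $HH_*(\sK_w)$ is non-zero and concentrated in degree $m \bmod 2$.
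\end{itemize}

The next lemma is the usual proof that $K$ generates, carried out with coefficients.

\begin{lem}\label{lem:coeff}
Let $B$ be a proper dg algebra, and $b \in (p)B[[p]]$ an odd element with $db + b^2 = w$. Then the dg algebra $(B[[p]],d+[b,-])$ is Morita equivalent to $B \otimes \sK_w$. The induced isomorphism of its Hochschild cohomology over $\bk$ with $HH^*(B) \otimes \Jac(w)$ takes the class of a central element $g \in \bk[[p]]$ to $1 \otimes g$.
\end{lem}
\begin{proof}
Let $\cT$ be the following pretriangulated dg category, linear over $\bk[[p]]$. Its objects are pairs $(V,\beta)$, where $V$ is a finite-dimensional super vector space and $\beta \in (\End(V) \otimes B)[[p]]$ is odd, with $d\beta + \beta^2 = w$. The morphism spaces are $(\Hom(V,V') \otimes B)[[p]]$, with the differential twisted by $\beta$ and $\beta'$.

This category contains $E = (\bk,b)$ and $K$. The endomorphism algebra of $E$ is the algebra in the statement. That of $K$ contains $B \otimes \sK_w$. The inclusion is a quasi-isomorphism, since $B$ is homotopy equivalent to a finite-dimensional complex. We show that $E$ and $K$ generate the same thick subcategory.

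Let $E' = (\Theta, \sum p_i\iota_i + b)$ be the tensor product of $E$ with the Koszul complex of $p_1,\ldots,p_m$. Filter $hom(E',K)$ by weight, with $p$ in the role of $t$. The associated graded differential is $d + [\sum p_i\iota_i,-]$, so the part of positive weight is acyclic by Lemma \ref{lem:koszul}. The differential of the identity matrix has positive weight. We can therefore correct the identity matrix, by terms of positive weight, to a closed invertible morphism. Hence $K \cong E'$ lies in the triangulated hull of $E$.

Differentiating $db+b^2 = w$ shows that each $\partial w/\partial p_i$ acts null-homotopically on $E$. So does each $p_i^N$, for $N$ large. Thus $E$ is a summand of its tensor product with the Koszul complex of $p_1^N,\ldots,p_m^N$. By the octahedral axiom, that tensor product lies in the triangulated hull of $E'$.

This proves the Morita equivalence. The classes of $g$ correspond, because both are restricted from $\cT$. Finally, $HH^*(B \otimes \sK_w) = HH^*(B) \otimes HH^*(\sK_w)$ because $\sK_w$ is smooth.
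\end{proof}

\subsection{Smoothness and duality}

We call a proper algebra $A$ \emph{weakly Calabi--Yau} if its linear dual $A^\vee$ is quasi-isomorphic to a shift of $A$ as a bimodule. Like smoothness, this property is Morita invariant. We write $A^{\mathrm{en}} = A \otimes A^{op}$. The first lemma below is the standard argument that Calabi--Yau categories have no semiorthogonal decompositions.

\begin{lem}\label{lem:connected}
Let $A$ be weakly Calabi--Yau, and suppose that $HH^{\ev}(A)$ has no idempotents other than $0$ and $1$. Then any non-zero $Z \in \Perf(A)$ whose endomorphism algebra is smooth is a split-generator.
\end{lem}
\begin{proof}
For any $Y \in \Perf(A)$, the module $hom(Z,Y)$ has finite-dimensional cohomology. It is therefore perfect over the smooth algebra $hom(Z,Z)$. This gives a triangle $Y' \to Y \to Y''$, where $Y'$ is split-generated by $Z$ and $hom(Z,Y'')$ is acyclic. By duality, $hom(Y'',Z)$ is acyclic too.

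So $\Perf(A)$ is the orthogonal direct sum of the thick subcategory generated by $Z$ and its complement. The projection is an idempotent in $HH^{\ev}(A)$, so the complement is zero.
\end{proof}

Let $Cl_1 = \bk[\varepsilon]/(\varepsilon^2+1)$, with $\varepsilon$ odd. The next lemma is an instance of the principle that a two-dimensional field theory is invertible if its value on the circle is invertible, compare \cite{SP}.

\begin{lem}\label{lem:clifford}
Suppose that $\bk$ is algebraically closed. Let $B$ be a proper dg algebra with $HH^*(B) = \bk$, such that $B \otimes \sK_w$ is smooth and weakly Calabi--Yau. Then $B$ is quasi-isomorphic to $\End(V)$ or to $\End(V) \otimes Cl_1$, for some finite-dimensional super vector space $V$.
\end{lem}
\begin{proof}
As $\sK_w$ is proper, a perfect bimodule over $B \otimes \sK_w$ restricts to a perfect bimodule over $B$. The diagonal restricts to $B \otimes H(\sK_w)$, so $B$ is smooth.

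Restricting the Calabi--Yau isomorphism shows that $B^\vee$ is a summand of a sum of shifts of the diagonal bimodule $B$. The latter has endomorphism algebra $HH^*(B) = \bk$. So $B^\vee$ is itself a sum of shifts of $B$, and by dimension it is a single shift.

Hence $B^{\mathrm{en}}$ is weakly Calabi--Yau, and $HH^*(B^{\mathrm{en}}) = \bk$ by the K\"unneth formula. By Lemma \ref{lem:connected}, the diagonal bimodule split-generates $\Perf(B^{\mathrm{en}})$. So the free bimodule is a sum of shifts of the diagonal, and $H(B) \otimes H(B)^{op}$ is a matrix superalgebra.

It follows that $H(B)$ is a simple superalgebra. It therefore has one of the two stated forms \cite{Wal}. These algebras are separable, so their Hochschild cohomology vanishes in positive length. Thus $B$ is formal.
\end{proof}

\section{The Legendre transform}\label{sec:legendre}

\subsection{Statement}

Let $p = (p_1,\ldots,p_m)$, $y = (y_1,\ldots,y_r)$ and $y' = (y_{m+1},\ldots,y_r)$, where $r \ge m$. Let $U \in \bk[[p,y']]$. Suppose that $w = U|_{y'=0}$ lies in $(p)^2$ and has finite-dimensional Jacobian ring. Put $F = U - \sum_{i \le m} y_ip_i$, and
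$$\Jac(F) := \bk[[p,y]]/(\partial F/\partial p_1,\ldots,\partial F/\partial p_m) \cong \bk[[p,y']].$$
Under this isomorphism, $y_i$ corresponds to $\partial U/\partial p_i$ for $i \le m$.

\begin{thm}\label{thm:split}
Let $A \neq 0$ be a finite-dimensional minimal algebra, and $\cA$ a strictly unital deformation of it over $\bk[[y]]$. Suppose there is a unital homomorphism of $\bk[[y]]$-algebras
$$c:\Jac(F) \to HH^{\ev}(\cA/\bk[[y]]), \qquad c(-\partial F/\partial y_a) = \KS(\partial/\partial y_a) \quad \text{for all } a.$$
Then there are a proper dg algebra $B$ with $H(B) \neq 0$, and an odd element $b \in (p)B[[p]]$ with $db+b^2 = w$, such that:
\begin{enumerate}
\item $\cA$ is equivalent over $\bk[[y]]$ to the curved dg algebra $B[[p,y]]$, with differential $d+[b,-]$ and curvature $w-F$;
\item $A$ is Morita equivalent to $B \otimes \sK_w$, and the reduction of $c$ at $y=0$ becomes the map
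$$\Jac(w) \to HH^*(B) \otimes \Jac(w), \qquad g \mapsto 1 \otimes g.$$
\end{enumerate}
We may take $B$ to be any dg algebra in its quasi-isomorphism class.
\end{thm}

The proof occupies the rest of this section. We construct a curved algebra $\cE$ over $\bk[[t,p,y]]$. We then regard it as a deformation in two ways, first over $\bk[[y]]$ and then over $\bk[[p,y]]$.

\subsection{Construction}

Let $\cA'$ be obtained from $\cA$ by substituting $y_i + t_i$ for $y_i$, for $i \le m$. Consider the strictly unital curved algebra
$$(\cA'[[p]] \otimes C)\big(-\textstyle\sum p_it_i\big),$$
whose underlying module is $(A \otimes C)[[t,p,y]]$. Here cochains $\varphi$ of $\cA'$, including its $A_\infty$ structure, are extended to matrices by
$$(a_1 \otimes x_1,\ldots,a_k \otimes x_k) \mapsto \pm\varphi(a_1,\ldots,a_k) \otimes x_1\cdots x_k.$$
Give $A$, $p$ and $y$ weight zero. The module is the product of its weight spaces, and all weights are at least $-m$.

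Let $\mu^0_{\cA'}|_{y=0} = \sum t_ic_i + O(t^2)$. Then $c_i \in A$ is the length-zero component of $c(p_i)|_{y=0}$. Taking the length-zero component is a ring homomorphism $HH^*(A) \to H(A) = A$. Since $p_i$ is nilpotent in $\Jac(w)$, the $c_i$ are commuting nilpotent elements.

\begin{lem}\label{lem:MC}
There is an odd element $\delta = \delta_0 + \delta_1 + \delta_2 + \cdots$ of $(A \otimes C)[[t,p]]$, with $\delta_j$ of weight $j$ and
$$\delta_0 = \sum t_i\iota_i, \qquad \delta_1 = \sum (p_i - c_i)\theta_i,$$
which solves the Maurer--Cartan equation at $y=0$.
\end{lem}
\begin{proof}
Set $y=0$. By strict unitality, twisting by $\delta_0$ only adds $[\delta_0,-]$ to $\mu^1$. After this, the weight-preserving part of $\mu^1$ is $[\delta_0,-]$, since $A$ is minimal. The curvature has positive weight. Its weight-one part is $\sum t_i(c_i-p_i)$, which is cancelled by $[\delta_0,\delta_1]$.

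Suppose that the curvature has weight at least $j \ge 2$ after twisting by $\delta_0 + \cdots + \delta_{j-1}$. The relation $\mu^1(\mu^0) = 0$ shows that its weight-$j$ part is closed under $[\delta_0,-]$. By Lemma \ref{lem:koszul} we can cancel it by a choice of $\delta_j$.
\end{proof}

For a cochain $\varphi$, we define
$$\varphi^\delta(x_1,\ldots,x_k) := \sum \varphi(\delta,\ldots,\delta,x_1,\delta,\ldots,\delta,x_k,\delta,\ldots,\delta).$$
This converges when $\varphi$ is the $A_\infty$ structure, or is the extension of a normalized cochain of $\cA'[[p]]$. Indeed, $\delta_0$ can then be inserted only in $\mu^2$, and $\delta - \delta_0$ has positive weight. The operation $\varphi \mapsto \varphi^\delta$ commutes with the brace operations, as for bounding cochains.

We define $\cE$ to be $(A \otimes C)[[t,p,y]]$ with the twisted structure $\mu^\delta$. It is strictly unital, and its curvature vanishes at $y=0$.

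\subsection{As a deformation over $\bk[[y]]$}

Let $\cE' \subset \cE$ be the set of $x$ such that
$$\pi \circ x|_{t=0} = a \otimes \pi \quad \text{for some } a \in A[[y]],$$
and put $\rho(x) = a$. Note that $a$ is required to be independent of $p$. We have $\delta \in \cE'$ and $\rho(\delta) = 0$, since $\delta|_{t=0}$ has positive weight.

It follows that $\cE'$ is a subalgebra, and that $\rho: \cE' \to \cA$ is a strict morphism over $\bk[[y]]$. Likewise, if $\varphi$ is a normalized cochain of $\cA'$, then $\varphi^\delta$ preserves $\cE'$, and $\rho$ intertwines it with $\varphi|_{t=0}$.

\begin{lem}\label{lem:inversion}
The maps $\cA \xleftarrow{\rho} \cE' \hookrightarrow \cE$ are equivalences of deformations over $\bk[[y]]$. Moreover, the algebra $B_0 := \cE/(p,y)$ is proper and $H(B_0) \neq 0$.
\end{lem}
\begin{proof}
Set $y=0$, and let $\cN = \ker \rho$. This is also the kernel of the surjection
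$$\cE \to M := (A \otimes \Hom(\Theta,\bk))[[p]], \qquad x \mapsto \pi \circ x|_{t=0}.$$
The associated graded of $\cN$ for the weight filtration has differential $[\delta_0,-]$, and is acyclic by Lemma \ref{lem:koszul}. So $\cN$ is acyclic, and $\rho$ is a quasi-isomorphism.

To treat the inclusion, we must show that $A = \cE'/\cN \to M$ is a quasi-isomorphism. The complex $M$ lies in weights $-m,\ldots,0$. Its differential raises weight by at least one, and the leading part is right multiplication by $\pm\delta_1$. This leading part is the Koszul differential for the commuting operators $p_i - c_i$ on $A[[p]]$.

As the $c_i$ are nilpotent, we can take the $p_i-c_i$ as new power series variables. So the Koszul homology is concentrated in weight zero, and the constants $A$ map isomorphically onto it. This proves the first claim.

The argument for $\cN$ also applies at $p=0$. It shows that $B_0$ is quasi-isomorphic to the finite-dimensional complex $M/(p)$. If $B_0$ were acyclic, then $\cE/(y)$ would be acyclic by $p$-adic completeness, which contradicts $A \neq 0$.
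\end{proof}

\subsection{As a deformation over $\bk[[p,y]]$}

Now put $R = \bk[[p,y]]$, and regard $\cE$ as a deformation of $B_0$ over $R$. Thus $t$ is no longer a parameter, but a part of the underlying vector space of $B_0$. Substituting $y_i+t_i$ for $y_i$, twisting by $\delta$, and restricting scalars all respect differentials and cup products. Composing them with $c$ gives a unital homomorphism of $\bk$-algebras
$$\psi: \Jac(F) \to HH^{\ev}(\cE/R).$$
Let $\tau_i \in HH^{\ev}(\cE/R)$ be the class of $t_i \cdot 1$. By construction,
\begin{equation}\label{eq:psiy}
\psi(y_i) = y_i + \tau_i \quad (i \le m), \qquad \psi(y_a) = y_a \quad (a>m).
\end{equation}

\begin{lem}\label{lem:KS}
In $HH^*(\cE/R)$ we have
$$\psi(p_i) = p_i, \qquad \KS(\partial/\partial p_i) = -\tau_i, \qquad \KS(\partial/\partial y_a) = \psi(-\partial F/\partial y_a).$$
\end{lem}
\begin{proof}
Let $\mu = \mu_{\cA'} - \sum p_it_i \cdot 1$ be the structure before twisting. Let $\partial$ be the derivative with respect to any one of the variables $t$, $p$, $y$. Then
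$$\partial(\mu^\delta) = (\partial\mu)^\delta + \mu^\delta\{\partial\delta\}.$$
The last term is the coboundary of the length-zero cochain $\partial\delta$. Taking $\partial = \partial/\partial p_i$ and $\partial = \partial/\partial y_a$ gives the second and third formulae.

Taking $\partial = \partial/\partial t_i$ shows that $\partial(\mu^\delta)$ represents $\psi(-\partial F/\partial y_i) - p_i = \psi(p_i) - p_i$. But the operator $\partial/\partial t_i$ on $\cE$ is $R$-linear and kills the unit, so it is a normalized cochain of length one. Its coboundary is $\pm\partial(\mu^\delta)$. This gives the first formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Identify $\Jac(F)$ with $\bk[[p,y']]$, and work in the Hochschild cohomology of $\cE/\fm^N$ for a fixed $N$. By \eqref{eq:psiy} and Lemma \ref{lem:KS}, $\psi$ sends each of the variables $p$, $y'$ to the corresponding scalar. Hence it kills the ideal $(p,y')^N$, and sends every $g \in \bk[[p,y']]$ to the scalar $g$. Applying this to $g = \partial U/\partial p_i$, which equals $y_i$ in $\Jac(F)$, we find
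$$\tau_i = \partial U/\partial p_i - y_i = \partial F/\partial p_i.$$
Each $\partial F/\partial y_a$ also lies in $\bk[[p,y']]$. So Lemma \ref{lem:KS} gives
$$\KS(\partial/\partial p_i) = -\partial F/\partial p_i, \qquad \KS(\partial/\partial y_a) = -\partial F/\partial y_a.$$

Thus Lemma \ref{lem:trivial} applies to $\cE(F)$. Let $B$ be any dg algebra quasi-isomorphic to $B_0$, and choose a strictly unital $A_\infty$ quasi-isomorphism $B_0 \to B$. We obtain a strictly unital equivalence over $R$,
$$\Phi: \cE \to B[[p,y]](-F).$$

Put $b = \Phi^0|_{y=0}$. Since $\cE$ is uncurved at $y=0$, the length-zero part of the equation for $\Phi$ gives $db + b^2 = w$. Twist the target of $\Phi$ by $b$, and subtract $b$ from $\Phi^0$. This gives a morphism from $\cE$ to the curved dg algebra in (1), whose length-zero component vanishes at $y=0$. Its reduction at $y=0$ is a quasi-isomorphism, because it is one modulo $p$. Together with Lemma \ref{lem:inversion}, this proves (1).

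The Morita equivalence in (2) follows from Lemma \ref{lem:coeff}. It remains to follow the class $c(p_i)|_{y=0} \in HH^*(A)$. We saw that $\rho$ intertwines $\varphi^\delta$ with $\varphi|_{t=0}$. So under Lemma \ref{lem:inversion} this class corresponds to $\psi(p_i)$, which is the class of the central element $p_i$. That class is preserved by $\Phi$, which is strictly unital and $R$-linear. It then goes to $1 \otimes p_i$ by Lemma \ref{lem:coeff}. Since the $p_i$ generate $\Jac(w)$, this proves (2).
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\subsection{Big quantum cohomology}

The following lemma is a formal version of results in \cite{Her,HMT}.

\begin{lem}\label{lem:gen}
Suppose that $\cQ_e$ is regular. Then:
\begin{enumerate}
\item $\cQ_e = \Lambda[[p,y']]$, and the right-hand side of \eqref{eq:U} is closed;
\item $\cQ_e \cong \Jac(F)$ as $\Lambda[[y]]$-algebras, with $\eta_a = -\partial F/\partial y_a$;
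\item $e \star QH$ has no odd part.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\cQ = \Lambda[[y]][\eta]/J$. The ideal $J$ is generated by the elements
$$r_{ab} = \eta_a\eta_b - \sum_c \gamma_{ab}^c(y)\eta_c,$$
where the $\gamma_{ab}^c$ are the structure constants of $\star$, together with the linear relation setting the unit equal to $1$.

We first check that $J$ is closed under the canonical Poisson bracket. To lighten the notation, write $a$ for $\alpha_a$ and $ab$ for $a \star b$. The tensor $[a,b,c] = \partial_a(b \star c)$ is given by Gromov--Witten invariants, so it is symmetric, and it vanishes when one entry is the unit. The latter fact deals with the linear relation. Modulo $J$, the bracket $\{r_{ab},r_{cd}\}$ equals, up to sign,
$$a[b,c,d] + b[a,c,d] - [ab,c,d] - c[a,b,d] - d[a,b,c] + [a,b,cd].$$
This is $\partial_d(a(bc) - (ab)c) + \partial_a(b(cd) - (bc)d)$, which vanishes by associativity.

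The ring $\cQ_e$ is regular of dimension $r$. So near its closed point, $J$ is generated by $r$ functions with independent differentials. Their Hamiltonian vector fields span the tangent sheaf of $\Sigma = \operatorname{Spf}\cQ_e$. Hence $\sum dy_a \wedge d\eta_a$ vanishes on $\Sigma$.

A tangent vector at the closed point of $\Sigma$ is a pair $(v,\xi)$, with $v \in H^{\ev}(X;\Lambda)$ and $\xi$ in the dual space. Those with $v=0$ form the space $(\fn/\fn^2)^\vee$. Suppose that $dp$ and $dy'$ vanish on $(v,\xi)$. Then $v$ is a combination of $\alpha_1,\ldots,\alpha_m$. By isotropy it is annihilated by $(\fn/\fn^2)^\vee$, so $v=0$. Then $\xi \in (\fn/\fn^2)^\vee$ kills $\alpha_1,\ldots,\alpha_m$, so $\xi=0$.

Thus $(p,y')$ is a regular system of parameters. The differential of the right-hand side of \eqref{eq:U} is $\sum dy_a \wedge d\eta_a = 0$. This proves (1), and (2) is a restatement of \eqref{eq:U}.

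For (3), let $u,u'$ be odd elements of the $e$-summand of $H^*(X;\Lambda)[[y]]$. Then $u \star u' \in \cQ_e$ has square zero, so it vanishes. Hence $\langle u,u'\rangle = 0$. The Poincar\'e pairing is non-degenerate on the summand, so its odd part is zero.
\end{proof}

In particular $\Jac(w) = Q_e$ is non-zero and finite-dimensional. So $F$ satisfies the assumptions of Section \ref{sec:legendre}, with $\bk = \Lambda$.

\subsection{Closed--open and open--closed maps}

The next proposition collects the published input from Floer theory. Let $L$ be a finite direct sum of objects of $\cF$. Let $A = hom(L,L)$, which is a proper algebra.

\begin{prop}\label{prop:input}
The following hold.
\begin{itemize}
\item[(F1)] There are a deformation $\cA$ of $A$ over $\Lambda[[y]]$, and a homomorphism of $\Lambda[[y]]$-algebras $\CO:\cQ \to HH^*(\cA/\Lambda[[y]])$, with $\CO(\alpha_a) = \KS(\partial/\partial y_a)$. At $y=0$ this is the restriction of the unital homomorphism $\CO: QH \to HH^*(A)$.
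\item[(F2)] There are a $QH$-linear map $\OC: HH_*(A)[-n] \to QH$, and a bimodule map $\CY: A[-n] \to A^! = \RHom_{A^{\mathrm{en}}}(A,A^{\mathrm{en}})$, such that
$$\CO \circ \OC = \pm\, \bar\mu \circ \CY_*.$$
Here $\bar\mu: A^! \otimes_{A^{\mathrm{en}}} A \to \RHom_{A^{\mathrm{en}}}(A,A)$ is the evaluation map.
\item[(F3)] The functional $\tr = \int_X \OC(-)$ induces a quasi-isomorphism of bimodules $A \to A^\vee[-n]$. In particular, $\varphi \mapsto \tr(\varphi \cap -)$ is an isomorphism from $HH^*(A)$ to the dual of $HH_*(A)$, of parity $n$.
\end{itemize}
\end{prop}
\begin{proof}
For (F1), add $\sum y_a\alpha_a$ to the bulk class, using Morse cocycles which represent a basis defined over $\C$. This gives a morphism of coefficient rings $R^{\mathrm{big}} \to \Lambda_0[[y]]$. The bounding cochains of $L$ become pre-bounding cochains, whose curvature vanishes at $y=0$. Twisting by them and extending scalars to $\Lambda[[y]]$ defines $\cA$. The chain-level closed--open map of \cite[Section 5.3]{She25} is multiplicative up to homotopy, and is the derivative of the $A_\infty$ structure in the bulk directions. Twisting preserves both properties. Unitality is part of \cite[Theorem 1.12]{She25}. The statement is invariant under linear changes of the coordinates $y$ over $\Lambda$.

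Part (F2) is \cite[Theorems 1.13 and 1.14]{She25}, applied to the summands of $L$ and tensored with $\Lambda$.

Part (F3) is the weak proper Calabi--Yau structure, compare \cite[Section 2.8]{She16} and \cite{GS}. Its leading term is a map of finite free complexes over $\Lambda_0$. Modulo the maximal ideal, this is Poincar\'e duality for the Floer complexes of compact exact Lagrangians \cite[Section 12j]{Sei}. So it is a quasi-isomorphism by Nakayama's lemma.
\end{proof}

Suppose from now on that $\cQ_e$ is regular and $L_e \neq 0$. Apply Lemma \ref{lem:normal} to the length-zero component of $\CO(e)$. This gives a strictly unital deformation $\cA_e$ of a minimal model $A_e$ of $hom(L_e,L_e)$, which is a factor of $\cA$. By the last part of that lemma, $\CO$ induces a unital homomorphism
$$\cQ_e \to HH^*(\cA_e/\Lambda[[y]]).$$
By (F1) and Lemma \ref{lem:gen}, it satisfies the hypothesis of Theorem \ref{thm:split}. We obtain a dg algebra $B$ and a Morita equivalence between $A_e$ and $B \otimes \sK_w$, under which the closed--open map becomes
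\begin{equation}\label{eq:CO}
Q_e = \Jac(w) \to HH^*(B) \otimes \Jac(w), \qquad g \mapsto 1 \otimes g.
\end{equation}
This map is injective, because $H(B) \neq 0$.

\subsection{Cardy condition}

The proof of the next lemma follows \cite{Abo,Gan,AFOOO}.

\begin{lem}\label{lem:cardy}
The algebra $A_e$ is smooth, and $\CO: Q_e \to HH^*(A_e)$ is an isomorphism.
\end{lem}
\begin{proof}
Let $I \subset QH$ be the image of $\OC$, which is an ideal. Suppose that $x \in Q_e$ is orthogonal to $I$. For every $a \in HH_*(A)$ we then have
$$\tr(\CO(x) \cap a) = \int_X x \star \OC(a) = 0.$$
So $\CO(x)=0$ by (F3), and $x=0$ by the injectivity of \eqref{eq:CO}. By Lemma \ref{lem:gen}(3), $Q_e$ is the whole of $e \star QH$, and the pairing on it is non-degenerate. Hence $e \in I$.

By (F2), $\CO(e)$ lies in the image of $\bar\mu$. So this endomorphism of the diagonal bimodule factors through a perfect bimodule. It is the projection onto $A_e$, so $A_e$ is smooth.

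The map $A \otimes_{A^{\mathrm{en}}} M[-n] \to \RHom_{A^{\mathrm{en}}}(A,M)$ induced by $\CY$ is natural in the bimodule $M$. Taking $M = A$, we see that the image of $\bar\mu \circ \CY_*$ is an ideal of $HH^*(A)$. This ideal contains $\CO(e)$, so it contains the factor $HH^*(A_e)$. By (F2) it lies in the image of $\CO$. This proves surjectivity.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:big}]
By \eqref{eq:CO} and Lemma \ref{lem:cardy}, $HH^*(B) = \Lambda$ and $B \otimes \sK_w$ is smooth. It is weakly Calabi--Yau by (F3). By Lemma \ref{lem:clifford}, we may therefore take $B$ in Theorem \ref{thm:split} to be $\End(V)$ or $\End(V) \otimes Cl_1$, with zero differential.

In the first case, $E = (V[[p]],b)$ is a matrix factorization of $w$. Theorem \ref{thm:split}(1) identifies $\cA_e$ with $\End(E)[[y]]$, with curvature $w-F$.

In the second case, embed $Cl_1$ in the endomorphisms of the exterior algebra $\Lambda[\theta]$ on one odd generator, by $\varepsilon \mapsto \iota - \theta$. Its image supercommutes with $\iota + \theta$. So
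$$E = \big((V \otimes \Lambda[\theta])[[p,x]],\ b + x(\iota+\theta)\big)$$
is a matrix factorization of $w + x^2$. The inclusion of $(B[[p]],[b,-])$ into $\End(E)$ is a quasi-isomorphism, because modulo $p$ it is obtained from the quasi-isomorphism $Cl_1 \to \sK_{x^2}$ by tensoring with $\End(V)$. So again $\cA_e$ is equivalent to $\End(E)[[y]]$, with curvature $w-F$.

In both cases, the proof of Lemma \ref{lem:coeff}, with coefficients in a matrix algebra, shows that $E$ split-generates its category of matrix factorizations. By (F3) and Lemma \ref{lem:cardy}, $HH_*(A_e)$ is concentrated in degree $n \bmod 2$. So the number of variables is congruent to $n$, and
$$\Perf(A_e) \simeq \MF(w^\natural).$$
The description of the closed--open map is \eqref{eq:CO}.

Finally, let $L'$ be any object of $\cF$, and apply the preceding results to $L \oplus L'$. The endomorphism algebra of $L_e \oplus L'_e$ is weakly Calabi--Yau, and its Hochschild cohomology is the local ring $Q_e$. Since $A_e$ is smooth, Lemma \ref{lem:connected} shows that $L_e$ split-generates $L'_e$. Hence $\cF_e = \Perf(A_e)$.
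\end{proof}

\subsection{Landau--Ginzburg mirrors}

\begin{proof}[Proof of Theorem \ref{thm:mirror}]
Write $G_0 = G|_{y=0}$. We first show that the functions $\partial G/\partial x_j$ have independent differentials at the origin. If not, there is a non-zero vector $v$ in the $x$-directions such that $d(\partial_vG)(0) = 0$. Then $g \mapsto (\partial_vg)(0)$ descends to a non-zero functional on $\Jac(G_0) = Q_e$. It kills the classes $\partial G/\partial y_a$, which span $Q_e$. This is a contradiction, so $\cQ_e$ is regular.

By Theorem \ref{thm:main}, it now suffices to show that $\MF(G_0) \simeq \MF(w^\natural)$. Choose the basis $\alpha_a$ as in the introduction, set $y'=0$, and write $t = (y_1,\ldots,y_m)$. Consider the function
$$H(x,t,p) = G(x,t) + \sum t_ip_i.$$
For fixed $x$, it has a non-degenerate critical point in the variables $(t,p)$, with critical value $G_0(x)$.

The critical locus of $H$ in the variables $(x,t)$ has coordinate ring $\cQ_e/(y') = \Lambda[[p]]$. So for fixed $p$, there is a non-degenerate critical point in $(x,t)$. The critical value vanishes at $p=0$, and its derivatives are $t_i = \partial w/\partial p_i$. It is therefore equal to $w(p)$.

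We apply the formal Morse lemma with parameters to each description. It shows that $G_0$ plus a non-degenerate quadratic form in $2m$ variables is right-equivalent to $w$ plus one in $d+m$ variables. Since $d \equiv n \bmod 2$, the claim follows by Kn\"orrer periodicity \cite{Kno,Dyc}.
\end{proof}

\subsection{Symplectic Grassmannians}

\begin{proof}[Proof of Corollary \ref{cor:IG}]
The variety $X$ is a hyperplane section of $G(2,2k)$. It has dimension $n = 4k-5$ and Fano index $N = 2k-1$. By \cite{CKMPS}, its big quantum cohomology is regular, and $QH$ has exactly one non-reduced factor, which is $\Lambda[x]/(x^{k-1})$. Thus $m=1$, and $w$ is right-equivalent to $x^k$. As $n$ is odd, $w^\natural = w$.

The dual variety of $G(2,2k)$ is the Pfaffian hypersurface. So a Lefschetz pencil of hyperplane sections with base locus $D$ has singular fibres. A vanishing cycle is a Lagrangian sphere in $X \setminus D$, which can be moved into the Liouville subdomain by the Liouville flow.

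Let $L$ be any Lagrangian sphere in that subdomain. It is exact, and admits a grading and a spin structure. The small relative Fukaya category is $\Z$-graded, with Novikov variable $q$ of degree $2N = n+3$. Transfer the curved $A_\infty$ structure of $L$ to $H^*(S^n;\C)[q]$. Its curvature and differential vanish for degree reasons. So $L$ admits a bounding cochain, and $HF^*(L,L) = H^*(S^n;\Lambda)$.

The algebra $QH$ is generated by the two Chern classes of the tautological subbundle, which have degrees $2$ and $4$. For degree reasons again, both vanish under the character $QH \to HF^{\ev}(L,L) = \Lambda$. They also vanish at the non-reduced point of $\operatorname{Spec} QH$. Indeed, that point is unique, so it is fixed by the action of the $N$th roots of unity coming from the grading, and $N>2$. Hence $L = L_e \neq 0$, and Theorem \ref{thm:main} gives $\cF_e \simeq \MF(x^k)$.

The indecomposable objects of $\MF(x^k)$ are the factorizations $x^j \cdot x^{k-j}$, for $0<j<k$. Their endomorphism algebras have total dimension $2\min(j,k-j)$. Our sphere is indecomposable, with two-dimensional endomorphism algebra, so it corresponds to $j=1$ or $j=k-1$. These two objects are shifts of each other.
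\end{proof}

\begin{thebibliography}{CKMPS}

\bibitem[Abo]{Abo} M. Abouzaid, \emph{A geometric criterion for generating the Fukaya category}, Publ. Math. IH\'ES 112 (2010).

\bibitem[AFOOO]{AFOOO} M. Abouzaid, K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Quantum cohomology and split generation in Lagrangian Floer theory}, arXiv:2606.12257.

\bibitem[BKP]{BKP} A. Blanc, L. Katzarkov and P. Pandit, \emph{Generators in formal deformations of categories}, Compos. Math. 154 (2018).

\bibitem[CHL]{CHL} C.-H. Cho, H. Hong and S.-C. Lau, \emph{Localized mirror functor constructed from a Lagrangian torus}, J. Geom. Phys. 136 (2019).

\bibitem[CKMPS]{CKMPS} J. A. Cruz Morales, A. Kuznetsov, A. Mellit, N. Perrin and M. Smirnov, \emph{On quantum cohomology of Grassmannians of isotropic lines, unfoldings of $A_n$-singularities, and Lefschetz exceptional collections}, Ann. Inst. Fourier 69 (2019).

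\bibitem[Dyc]{Dyc} T. Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).

\bibitem[EL]{EL} J. D. Evans and Y. Lekili, \emph{Generating the Fukaya categories of Hamiltonian $G$-manifolds}, J. Amer. Math. Soc. 32 (2019).

\bibitem[Gan]{Gan} S. Ganatra, \emph{Automatically generating Fukaya categories and computing quantum cohomology}, arXiv:1605.07702.

\bibitem[GPS]{GPS} S. Ganatra, T. Perutz and N. Sheridan, \emph{Mirror symmetry: from categories to curve counts}, arXiv:1510.03839.

\bibitem[GS]{GS} S. Ganatra and N. Sheridan, \emph{The cyclic open--closed map and variations of Hodge structures}, arXiv preprint (2025).

\bibitem[GM]{GM} W. Goldman and J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).

\bibitem[Her]{Her} C. Hertling, \emph{Frobenius manifolds and moduli spaces for singularities}, Cambridge University Press, 2002.

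\bibitem[HMT]{HMT} C. Hertling, Yu. Manin and C. Teleman, \emph{An update on semisimple quantum cohomology and $F$-manifolds}, Proc. Steklov Inst. Math. 264 (2009).

\bibitem[KR]{KR} A. Kapustin and L. Rozansky, \emph{Three-dimensional topological field theory and symplectic algebraic geometry II}, Commun. Number Theory Phys. 4 (2010).

\bibitem[Kn\"o]{Kno} H. Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987).

\bibitem[PeSm]{PeSm} N. Perrin and M. Smirnov, \emph{On the big quantum cohomology of coadjoint varieties}, arXiv:2112.12436.

\bibitem[PS]{PS} T. Perutz and N. Sheridan, \emph{Automatic split-generation for the Fukaya category}, arXiv:1510.03848.

\bibitem[Pre]{Pre} A. Preygel, \emph{Thom--Sebastiani and duality for matrix factorizations}, arXiv:1101.5834.

\bibitem[San]{San} F. Sanda, \emph{Computation of quantum cohomology from Fukaya categories}, Int. Math. Res. Not. (2021).

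\bibitem[SP]{SP} C. Schommer-Pries, \emph{Tori detect invertibility of topological field theories}, Geom. Topol. 22 (2018).

\bibitem[Sei]{Sei} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[She16]{She16} N. Sheridan, \emph{On the Fukaya category of a Fano hypersurface in projective space}, Publ. Math. IH\'ES 124 (2016).

\bibitem[She25]{She25} N. Sheridan, \emph{Constructing the big relative Fukaya category and its open--closed maps}, arXiv:2511.01656.

\bibitem[Smi]{Smi} J. Smith, \emph{Superfiltered $A_\infty$-deformations of the exterior algebra, and local mirror symmetry}, J. London Math. Soc. 104 (2021).

\bibitem[Tel]{Tel} C. Teleman, \emph{Gauge theory and mirror symmetry}, Proceedings of the International Congress of Mathematicians, Seoul, 2014.

\bibitem[Wal]{Wal} C. T. C. Wall, \emph{Graded Brauer groups}, J. Reine Angew. Math. 213 (1964).

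\end{thebibliography}

\end{document}
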